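\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\re}{Re}

\title{A Yoccoz inequality for linearizable resonances of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the holomorphic cylinders on which a H\'enon map of degree $d$
acts as multiplication by $\lambda$ are rigid, unless $\lambda$ satisfies an
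inequality of Yoccoz type. As a consequence, if a H\'enon map is formally
linearizable at a fixed point with resonant multipliers
$\lambda^a,\lambda^{-b}$, then $\lambda$ is algebraic and all its conjugates
have modulus between $1/d$ and $d$. This holds for any Jacobian and any order of
resonance. It rules out resonant rotation domains, whose existence is a question
of Bedford, outside an explicit countable set of multipliers. For the
multipliers in that set the question remains open.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{H\'enon map} is an automorphism of $\CC^2$ of the form
\[
f=h_m\circ\dots\circ h_1,\qquad h_j(x,y)=(y,\,P_j(y)-\delta_jx),
\]
where $\delta_j\neq0$ and $P_j$ is a monic polynomial of degree $d_j\geq2$. Its
\emph{degree} is $d=d_1\cdots d_m$ and its Jacobian is $\delta_1\cdots\delta_m$.
By \cite{FM}, every polynomial automorphism of $\CC^2$ with positive entropy is
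conjugate to such a map. We call a fixed point \emph{resonant} if its
multipliers are $\lambda^a$ and $\lambda^{-b}$, where $a,b$ are positive integers
and $\lambda$ is not a root of unity. When the Jacobian is $1$, this covers every
fixed point whose multipliers are not roots of unity.

At a resonant point there are infinitely many obstructions to formal
linearization, and one wants to know whether they can all vanish. The question
comes from the study of Fatou components. If the Jacobian has modulus one, each
bounded Fatou component is a rotation domain of rank one or two \cite{BS2}. At a
periodic point in a domain of rank one, a suitable iterate has multipliers
$(\lambda^a,\lambda^{b})$ or $(\lambda^a,\lambda^{-b})$. Siegel's theorem
produces domains of the first kind. Whether the second kind occurs is among the
questions raised by Bedford \cite{Bed}. Resonant points can be linearizable for
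automorphisms of rational surfaces \cite{BK} and for monomial maps, so an answer
has to use the global geometry of $f$. For a given map one can compute the first
obstructions, but we know of no published restriction that holds in all degrees
and for all periods.

Moser \cite{Mos} showed that a neighborhood of an area-preserving saddle, minus
its separatrices, is filled by invariant curves, and these extend along the
separatrices \cite{SOD}. In the complex domain they are cylinders on which the
map acts by a multiplier, and the saddle is linearizable exactly when this
multiplier is the same on all of them. This suggests the following definition.
For $|\lambda|>1$, a \emph{$\lambda$-cylinder} of $f$ is a holomorphic map
\[
\sigma\colon\CC^*\longrightarrow\CC^2,\qquad \sigma(\lambda z)=f(\sigma(z)).
\]
The $\lambda$-cylinders form a complex space $X$, on which $\CC^*$ acts by
rescaling $z$. Let $\cY_d$ be the set of numbers $e^L$ with $\re L>0$ such that
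\begin{equation}\label{eq:yoccoz}
\Big|L-2\pi i\,\frac pq\Big|^2\leq\frac{\log d}{q}\,\re L
\end{equation}
for some coprime integers $p$ and $q\geq1$. The inequality describes a disc of
diameter $(\log d)/q$ tangent to the imaginary axis, so
$\cY_d\subset\{1<|\lambda|\leq d\}$. It has the shape of the
Pommerenke--Levin--Yoccoz inequality \cite{Hub}, with discs half as large. We
first prove a general rigidity statement.

\begin{MainTheorem}\label{thm:A}
Let $f$ be a H\'enon map of degree $d$, and let $|\lambda|>1$ with
$\lambda\notin\cY_d$. Then every $\CC^*$-invariant holomorphic function on the
reduced space of $\lambda$-cylinders is locally constant.
\end{MainTheorem}

Linearizability at a resonant point produces a nontrivial deformation of the
constant cylinder. Since formal linearizability is preserved by field
automorphisms, Theorem \ref{thm:A} also constrains the case $|\lambda|=1$.

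\begin{MainTheorem}\label{thm:B}
Let $f$ be a H\'enon map of degree $d$ that is formally linearizable at a
resonant fixed point with multipliers $\lambda^a,\lambda^{-b}$. Then $\lambda$ is
an algebraic number, and every Galois conjugate $\lambda'$ of $\lambda$ satisfies
$|\lambda'|=1$, $\lambda'\in\cY_d$ or $1/\lambda'\in\cY_d$. In particular,
\[
1/d\leq|\lambda'|\leq d.
\]
\end{MainTheorem}

The theorem applies to a point of period $n$ with $d^n$ in place of $d$, and the
bound depends neither on the coefficients of $f$ nor on $a$ and $b$. For
instance, if the Jacobian is transcendental, no iterate of $f$ is linearizable at
a resonant point. If the Jacobian is $1$, every saddle with Lyapunov exponent
greater than $\log d$ has a nonlinear Birkhoff normal form. For comparison, the
positive exponent of the measure of maximal entropy is always at least $\log d$
\cite{BS3}. We do not settle Bedford's question completely: the algebraic
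multipliers allowed by Theorem \ref{thm:B} are not excluded, and we know no
example that realizes one.

In Section \ref{sec:prelim} we study cylinders of large norm and attach to them
a locally constant integer that controls their size. Theorems \ref{thm:A} and
\ref{thm:B} are deduced in Section \ref{sec:main}, as Theorem \ref{thm:rigid}
and Corollary \ref{cor:lin}.

\section{Preliminaries}\label{sec:prelim}
Fix a H\'enon map $f$ of degree $d$ and a number $\lambda$ with $|\lambda|>1$.
Extend $P_j,\delta_j,d_j$ periodically to all $j\in\ZZ$. A cylinder
$\sigma=(x_0,x_1)$ determines holomorphic functions $x_j$ on $\CC^*$ with
\begin{equation}\label{eq:rec}
x_{j+1}+\delta_jx_{j-1}=P_j(x_j),\qquad x_{j+m}(z)=x_j(\lambda z).
\end{equation}
We also put $w_j=x_j^{d_j}-x_{j+1}$, so that
\begin{equation}\label{eq:w}
|w_j-\delta_jx_{j-1}|\leq C\max(1,|x_j|)^{d_j-1}.
\end{equation}
The Green functions $G^\pm$ of $f$ are continuous, nonnegative and
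plurisubharmonic, and they satisfy (see \cite{BS1})
\begin{equation}\label{eq:green}
G^\pm\circ f=d^{\pm1}G^\pm,\qquad \max(G^+,G^-)=\log^+|\cdot|+O(1).
\end{equation}

We use the standard compactness properties of subharmonic functions
\cite[\S3.2]{Hor}. On a domain, a sequence that is locally bounded above has a
subsequence that converges in $L^1_\loc$ to a subharmonic function or tends
locally uniformly to $-\infty$. If $v_n\to v$ in $L^1_\loc$ and $z_n\to z$, then
$\limsup v_n(z_n)\leq v(z)$ (Hartogs' lemma). Subharmonic functions that agree
almost everywhere agree everywhere.

\subsection{The space of cylinders}
The quotient of $\CC^*\times\CC^2$ by $(z,\xi)\mapsto(\lambda z,f(\xi))$ is a
$\CC^2$-bundle over the elliptic curve $E=\CC^*/\lambda^\ZZ$, of the kind studied
in \cite{Dem}. Its sections are the $\lambda$-cylinders. By Douady's theorem
\cite{Dou}, they form a complex space $X$, with the topology of locally uniform
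convergence, which represents families of cylinders over arbitrary complex
spaces. The Laurent coefficients of $\sigma=\sum c_kz^k$ are holomorphic maps
$X\to\CC^2$. Set
\[
\|\sigma\|^2=\sum_k|c_k|^2,\qquad g(\sigma)=\log^+\|\sigma\|.
\]

\begin{lemma}\label{lem:bound}
For each $j$ and each compact set $K\subset\CC^*$ there is a constant $C$ such
that $\log^+|x_j|\leq C(1+g(\sigma))$ on $K$, for all $\sigma\in X$. In
particular, $g$ is proper on $X$.
\end{lemma}

\begin{proof}
By \eqref{eq:green} and Jensen's inequality, the mean of $G^\pm\circ\sigma$ on
the unit circle is at most $g(\sigma)+O(1)$. On the circle of radius
$|\lambda|^k$ this mean is multiplied by $d^{\pm k}$. On a compact subset of an
annulus, a nonnegative subharmonic function is bounded by a constant times the
sum of its means on the two boundary circles. This bounds $x_0$ and $x_1$, and
\eqref{eq:rec} bounds the other $x_j$. Properness follows from Montel's theorem.
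\end{proof}

As in the theory of Kempf and Ness, we call $\sigma$ \emph{balanced} if
$\|\sigma(r\,\cdot)\|\geq\|\sigma\|$ for all $r>0$. Balanced cylinders form a
closed set $\cB\subset X$. If $\sigma$ has nonzero coefficients of both positive
and negative index, there is a unique $r>0$ for which $\sigma(r\,\cdot)$ is
balanced, and we denote this cylinder by $\pi(\sigma)$. Otherwise we let
$\pi(\sigma)$ be the constant cylinder $c_0$. In both cases $\pi(\sigma)$ lies
in the closure of the orbit of $\sigma$.

\begin{lemma}\label{lem:retract}
The retraction $\pi\colon X\to\cB$ is continuous.
\end{lemma}

\begin{proof}
In the first case $\|\sigma(r\,\cdot)\|^2$ is a proper, strictly convex function
of $\log r$, so its minimum point varies continuously. In the second case, let
$\sigma_n\to\sigma$. We have $\|\pi(\sigma_n)\|\leq\|\sigma_n(r\,\cdot)\|$ for
every $r$. Hence the sequence $\pi(\sigma_n)$ is relatively compact, and each of
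its limits has constant term $c_0$ and norm at most $|c_0|$. Such a limit equals
$c_0$.
\end{proof}

\subsection{Limit potentials}
Let $\sigma_n\in\cB$ be a sequence with $g_n=g(\sigma_n)\to\infty$. We omit the
index $n$ from the functions $x_j$ and $w_j$. By Lemma \ref{lem:bound}, after
passing to a subsequence,
\[
g_n^{-1}\log^+|x_j|\longrightarrow u_j\quad\text{in }L^1_\loc(\CC^*)
\quad\text{for all }j,
\]
where the $u_j\geq0$ are subharmonic. We call $u=(u_j)$ a \emph{profile}, and we
say that the subsequence has profile $u$. Profiles form a compact subset of the
metrizable space $L^1_\loc(\CC^*)^\ZZ$. From \eqref{eq:rec} we get
$u_{j+m}(z)=u_j(\lambda z)$ and
\begin{equation}\label{eq:trop}
\max(u_{j-1},u_{j+1})=\max(u_{j-1},d_ju_j)=\max(d_ju_j,u_{j+1}).
\end{equation}
Define
\[
p_j=u_j+u_{j+1},\qquad \psi=\inf_{j\in\ZZ}p_j.
\]
Then $\psi(\lambda z)=\psi(z)$, and $p_{j\pm1}\leq(d+1)p_j$ by \eqref{eq:trop}.

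\begin{lemma}\label{lem:valley}
At every point of $\CC^*$ the following holds.
\begin{enumerate}
\item If $p_j\geq p_{j-1}$, then $u_{j+1}\geq d_ju_j$, with equality when
$p_j>p_{j-1}$. Moreover, $u_{j+2}=d_{j+1}u_{j+1}$ and $p_{j+1}\geq2p_j$.
\item If $p_j\geq p_{j+1}$, then $u_j\geq d_{j+1}u_{j+1}$, with equality when
$p_j>p_{j+1}$. Moreover, $u_{j-1}=d_ju_j$ and $p_{j-1}\geq2p_j$.
\end{enumerate}
Consequently, every local minimum of $j\mapsto p_j$ is global. Where $\psi>0$,
the infimum is attained at one index or at two consecutive ones.
\end{lemma}

\begin{proof}
The hypothesis of (1) says that $u_{j+1}\geq u_{j-1}$, so
$u_{j+1}=\max(u_{j-1},d_ju_j)$. This gives the first assertion. Then
\eqref{eq:trop} at the index $j+1$ gives $u_{j+2}=d_{j+1}u_{j+1}$, whence
$p_{j+1}\geq3u_{j+1}\geq2p_j$. Part (2) is symmetric. If the sequence $p_j$ has
no local minimum, it is monotone and decays geometrically in one direction, so
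$\psi=0$.
\end{proof}

The next lemma is a limiting form of Nevanlinna's second main theorem, in the
spirit of Eremenko and Sodin \cite{ES}. Its proof follows Ahlfors' method of
singular metrics.

\begin{lemma}\label{lem:smt}
Let $e\geq2$ and $g_n\to\infty$. Let $x,y,w$ be holomorphic functions on a plane
domain, depending on $n$, with $y+w=x^e$. Suppose that $g_n^{-1}\log|x|$,
$g_n^{-1}\log|y|$ and $g_n^{-1}\log|w|$ converge in $L^1_\loc$ to subharmonic
functions $v_0,v_1,v_2$. Then
\[
\Delta\big(v_0+v_1+v_2-\max(v_1,v_2)\big)\geq0.
\]
\end{lemma}

\begin{proof}
Put $R=(|y|^2+|w|^2)^{1/2}$ and $\theta=eyx'-xy'$, so that
$yw'-wy'=x^{e-1}\theta$. If $y/w$ is constant for infinitely many $n$, then
$v_1-v_2$ is constant and the claim is clear. So assume $\theta\not\equiv0$. Fix
$0<\eps<1/(3e)$ and set
\[
\Lambda=\frac{|yw'-wy'|^2}{R^4}\,H,\qquad
H=\Big(\frac{R^3}{|yw(y+w)|}\Big)^{2-2\eps}\geq1 .
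\]
Away from the common zeros of $y$ and $w$ we have
$\Delta\log R=2\Lambda/H\leq2\Lambda$.

As a function of $[y:w]\in\PP^1$, the factor $H$ lies in $L^s$ for some $s>1$.
Hence $H$ times the Fubini--Study form is a constant multiple of that form plus
$dd^c$ of a bounded function. Pulling back and integrating by parts, we get
$\int_K\Lambda=O(g_n)$ on compact sets $K$. By Jensen's inequality,
$\int_K\log^+\Lambda=O(\log g_n)$.

Now $\frac12\log\Lambda=A-B$, where
\[
A=\log|\theta|+(1-3\eps)\log R,\qquad
B=(1-e\eps)\log|x|+(1-\eps)\log|yw|
\]
are subharmonic. Thus $g_n^{-1}(\max(A,B)-B)\to0$ in $L^1_\loc$. We claim that,
as measures,
\[
\Delta\max(A,B)\geq(1-3\eps)\Delta\log R-2 .
\]
Away from the zeros of $xyw$, we have $\max(A,B)=A$ on the open set
$\{\Lambda>1\}$, and the right-hand side is nonpositive elsewhere. At a point
where $R$ vanishes to order $k$, both $A$ and $B$ have Lelong number at least
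$(1-3\eps)k$, so the inequality also holds for the atoms. This proves the claim.
Dividing by $g_n$ and passing to the limit gives
$(1-3\eps)\Delta\max(v_1,v_2)\leq\Delta(v_0+v_1+v_2)$. Let $\eps\to0$.
\end{proof}

Recall that the fine topology is the coarsest one for which all subharmonic
functions are continuous. We need two facts about the Riesz charge of a
difference of subharmonic functions; see \cite{Fug3}. First, two subharmonic
functions that are finite and equal on a finely open Borel set have the same
Riesz measure on that set. Second, if $v\geq0$ is a difference of locally bounded
subharmonic functions, then $\Delta v\geq0$ on $\{v=0\}$ (Grishin's lemma).

\begin{lemma}\label{lem:const}
For every profile, $\psi$ is a constant $\kappa\geq0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and put $\psi_\eps=\max(\psi,\eps)$. If
$\psi<\min_{|j|\leq J}p_j$ at some point, Lemma \ref{lem:valley} gives
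$\min(p_J,p_{-J})\leq2^{-J}p_0$ there. Hence, locally,
$\psi_\eps=\min_{|j|\leq J}\max(p_j,\eps)$ for large $J$. So $\psi_\eps$ is
locally a difference of bounded subharmonic functions. By Grishin's lemma,
$\Delta\psi_\eps\geq0$ on $\{\psi\leq\eps\}$.

We cover $\{\psi>\eps\}$ by countably many finely open Borel sets on which
$\Delta\psi_\eps\geq0$. A point with a single minimizing index $j$ lies in
$\{\eps<p_j<\min(p_{j-1},p_{j+1})\}$, where $\psi_\eps=p_j$. A point with
minimizing indices $j-1$ and $j$ satisfies $u_{j-1}=u_{j+1}\geq d_ju_j$, and it
lies in
\[
Q_j=\{\eps<\min(p_{j-1},p_j)<\min(p_{j-2},p_{j+1})\}.
\]
On $Q_j$ we have $\psi_\eps=u_j+\min(u_{j-1},u_{j+1})$. On
$Q_j\cap\{u_{j+1}>d_ju_j\}$ this equals $p_j$, by \eqref{eq:trop}. The points
that remain satisfy $u_{j-1}=u_{j+1}=d_ju_j>0$, so they lie in
\[
T_j=Q_j\cap\{u_{j-1}>(d_j-1)u_j,\ u_j>0,\ u_{j+1}>0\}.
\]

Pass to a subsequence along which $g_n^{-1}\log|x_j|$, $g_n^{-1}\log|x_{j+1}|$
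and $g_n^{-1}\log|w_j|$ have limits $v_0,v_1,v_2$. Then $\max(v_0,0)=u_j$ and
$\max(v_1,0)=u_{j+1}$. By \eqref{eq:w},
\begin{equation}\label{eq:wlim}
\max(v_2,(d_j-1)u_j)=\max(u_{j-1},(d_j-1)u_j).
\end{equation}
If $T_j$ is nonempty, none of the three limits is identically $-\infty$, and on
$T_j$ they are equal to $u_j,u_{j+1},u_{j-1}$. Therefore
$\psi_\eps=v_0+v_1+v_2-\max(v_1,v_2)$ on $T_j$, and Lemma \ref{lem:smt} gives
$\Delta\psi_\eps\geq0$ there.

Thus $\psi_\eps$ is subharmonic. It descends to the compact curve $E$, so it is
constant. This holds for every $\eps>0$.
\end{proof}

\subsection{Degenerate profiles}
The set $\cY_d$ enters only through the following lemma. The proof combines
Carleman's differential inequality \cite[Chapter 8]{Hay} with the comparison of
areas on $E$ that underlies Yoccoz's inequality \cite{Hub}.

\begin{lemma}\label{lem:yoccoz}
If some profile has $\kappa=0$, then $\lambda\in\cY_d$.
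\end{lemma}

\begin{proof}
We may assume that $g_n^{-1}G^\pm\circ\sigma_n$ converge to subharmonic functions
$U^\pm\geq0$. By \eqref{eq:green},
\[
U^\pm(\lambda z)=d^{\pm1}U^\pm(z),\qquad \max(U^+,U^-)=\max(u_0,u_1).
\]
Since $\sigma_n$ is balanced, $\max_{|z|=r}\log|\sigma_n|\geq g_n$ for every $r$.
By Hartogs' lemma, $\max(U^+,U^-)$ takes a value $\geq1$ on every circle $|z|=r$.
As $U^+$ tends to zero at $0$, and $U^-$ tends to zero at $\infty$, neither
function vanishes identically. Moreover,
\[
p_{km}\geq\max(d^kU^+,d^{-k}U^-)\geq\sqrt{U^+U^-}\quad\text{for all }k\in\ZZ.
\]
Since $p_{j\pm1}\leq(d+1)p_j$, the hypothesis $\kappa=0$ gives $U^+U^-=0$
everywhere.

Let $O$ be a fine component of $\{U^+>0\}$. The function equal to $U^+$ on $O$
and to zero elsewhere is subharmonic on $\CC$ \cite{Fug1}. The same holds for
each component $\lambda^kO$. By the Denjoy--Carleman--Ahlfors theorem
\cite[Chapter 8]{Hay}, if $k\geq2$ nonzero, nonnegative subharmonic functions on
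$\CC$ are positive on disjoint sets, then their maximum has order at least $k/2$.
As $U^+$ has finite order, $\lambda^kO=O$ for some $k\geq1$. Fine domains are
polygonally connected \cite{Fug2}, so $O$ contains a polygonal path from a point
$z$ to $\lambda^kz$. Its image in $E$ contains a simple closed curve $\gamma^+$
that does not lift to a closed curve in $\CC^*$. In the same way we find a curve
$\gamma^-$ in the image of $\{U^->0\}$.

The curves $\gamma^\pm$ are disjoint, hence isotopic. Write $\lambda=e^L$ and
$E=\CC/(\ZZ L+2\pi i\ZZ)$. Their common class, up to sign, is $v=qL-2\pi ip$,
with $p,q$ coprime and $q\geq1$. Lift $U^\pm$ to $\CC$. Let $V$ be equal to
$U^\pm$ on one strip bounded by consecutive lifts of $\gamma^\mp$, and to zero
outside it. Then $V$ is subharmonic and $V(\zeta+v)=d^{\pm q}V(\zeta)$.

Take orthonormal coordinates $(s,t)$ with $v=(|v|,0)$. Let
$M(s)=\int V(s,t)^2dt$, and let $\ell(s)$ be the measure of
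$\{t:V(s,t)>0\}$. The function $M$ is convex and not identically zero, and
$M(s+|v|)=d^{\pm2q}M(s)$. So it is positive and strictly monotone. We have
$V\in W^{1,2}_\loc$ and $\Delta(V^2)\geq2|\nabla V|^2$. The inequalities of
Cauchy--Schwarz and Wirtinger then give, for almost every $s$,
\[
M''\geq\frac{M'^2}{2M}+\frac{2\pi^2}{\ell^2}M\geq\frac{2\pi}{\ell}|M'|.
\]
Let $A^\pm=\int_0^{|v|}\ell\,ds$ be the area of the image of $\{U^\pm>0\}$ in
$E$. Integrating $M''/|M'|$ over a period, we obtain
\[
q\log d\geq\pi\int_0^{|v|}\frac{ds}{\ell}\geq\frac{\pi|v|^2}{A^\pm}.
\]
Since $A^++A^-\leq2\pi\re L$, it follows that $|v|^2\leq q\log d\cdot\re L$,
which is \eqref{eq:yoccoz}.
\end{proof}

\subsection{An integer invariant}
From now on we assume $\lambda\notin\cY_d$, so that every profile has $\kappa>0$.
Put $\alpha_j=1/(d_{j+1}+1)\leq1/3$ and $\beta_j=d_j/(d_j+1)\geq2/3$. Given a
profile, define
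\[
\tau_j=\begin{cases}
\alpha_j&\text{where }p_{j+1}\leq p_j,\\
u_{j+1}/\kappa&\text{on }O_j=\{p_j<\min(p_{j-1},p_{j+1})\},\\
\beta_j&\text{where }p_{j-1}\leq p_j.
\end{cases}
\]
By Lemma \ref{lem:valley}, the three sets partition $\CC^*$ and
$O_j=\{\alpha_j<\tau_j<\beta_j\}$. Furthermore,
\begin{equation}\label{eq:nest}
\tau_{j+m}(z)=\tau_j(\lambda z),\qquad
\{\tau_j<\beta_j\}\subset\{\tau_{j-1}=\alpha_{j-1}\}.
\end{equation}

\begin{lemma}\label{lem:tau}
The function $\tau_j$ is continuous. It equals $\alpha_j$ near $0$ and $\beta_j$
near $\infty$. On $O_j$ it is harmonic and nowhere locally constant, and
$u_j=\kappa(1-\tau_j)$. If a sequence of profiles $u^k$ converges to $u$, then
$\tau_j^k\to\tau_j$ uniformly on $\CC^*$.
\end{lemma}

\begin{proof}
Checking the three cases with Lemma \ref{lem:valley}, one finds
\begin{equation}\label{eq:tau}
\tau_j=\min\Big(\beta_j,\ \frac{\alpha_j}{\kappa}\inf_{i>j}p_i\Big)
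=\max\Big(\alpha_j,\ 1-\frac{1-\beta_j}{\kappa}\inf_{i<j}p_i\Big).
\end{equation}
The first expression is upper semicontinuous and the second is lower
semicontinuous, so $\tau_j$ is continuous. At each point, $\tau_i=\beta_i$ for
$i\gg0$ and $\tau_i=\alpha_i$ for $i\ll0$. By continuity and \eqref{eq:nest},
this holds uniformly on $1\leq|z|\leq|\lambda|$, which gives the behavior of
$\tau_j$ near $0$ and $\infty$.

On $O_j$ the subharmonic functions $u_j$ and $u_{j+1}$ have constant sum
$\kappa$, so they are harmonic. The function $\tau_j$ is not constant on any
component of $O_j$, since its boundary values lie in $\{\alpha_j,\beta_j\}$.

For the last assertion it suffices to argue along subsequences. So we may assume
that at some point $p_i^k\to p_i$ for all $i$. If $i$ is a minimizing index for
$u$ at that point, then $p_{i\pm2}>p_i$. For large $k$ the minimum for $u^k$ is
therefore attained between $i-2$ and $i+2$, and $\kappa^k\to\kappa$. Hartogs'
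lemma, applied to both expressions in \eqref{eq:tau}, shows that
$\tau_j^k(z_k)\to\tau_j(z)$ whenever $z_k\to z$. Hence the convergence is locally
uniform. By \eqref{eq:nest}, $\tau_j^k(z)>\alpha_j$ implies
$\tau_j^k(\lambda z)=\beta_j$, and $\tau_j^k(z)<\beta_j$ implies
$\tau_j^k(z/\lambda)=\alpha_j$. Thus, for large $k$, we have $\tau^k_j=\tau_j$
outside a fixed compact set.
\end{proof}

Harmonicity of $u_j$ says that $x_j$ has $o(g_n)$ zeros in a compact subset of
$O_j$. The central step of the proof is that it has none. We count the zeros of
the Wronskian that appears in the theorem of Stothers and Mason.

\begin{lemma}\label{lem:key}
The function $\tau_j$ has no critical point in $O_j$. If $\sigma_n$ has profile
$u$ and $K\subset O_j$ is compact, then $x_jx_{j+1}$ has no zero in $K$ for large
$n$.
\end{lemma}

\begin{proof}
Let $\omega_j=\partial\tau_j/\partial z$, a holomorphic function on $O_j$, and
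put $\theta_j=d_jx_{j+1}x_j'-x_jx_{j+1}'$. Since $x_{j+1}+w_j=x_j^{d_j}$,
\begin{equation}\label{eq:theta}
\theta_j=x_jx_{j+1}\Big(\log\frac{x_j^{d_j}}{x_{j+1}}\Big)'
=-x_jw_j\Big(\log\frac{x_j^{d_j}}{w_j}\Big)'.
\end{equation}
We write $\wind(F,\gamma)$ for the winding number of a function $F$ along a cycle
$\gamma$.

The critical values of $\tau_j$ are discrete in $(\alpha_j,\beta_j)$. For a
regular value $t$, the set $\Gamma_j(t)=\{\tau_j=t\}$ is a finite union of Jordan
curves, which we orient as the boundary of $\{\tau_j<t\}$. For each $j$, and
periodically in $j$, choose closed intervals $I_1<I_2<I_3$ of regular values in
$(\alpha_j,\beta_j)$ with $I_2<1/d_{j+1}$. For the index in the statement, we
choose them so that $\tau_j(K)$ lies between $I_2$ and $I_3$.

On $O_j$ we have $g_n^{-1}\log|x_j|\to u_j$ and
$g_n^{-1}\log|x_{j+1}|\to u_{j+1}$. On the open subset where
$\tau_j<1/d_{j+1}$ we have $u_j>(d_{j+1}-1)u_{j+1}$, so \eqref{eq:wlim} also
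gives $g_n^{-1}\log|w_{j+1}|\to u_j$ there. These limits are harmonic. Locally,
each of the three functions is thus the sum of a uniformly convergent harmonic
function and $g_n^{-1}\log|Q_n|$, where $Q_n$ is a monic polynomial of degree
$o(g_n)$. By Cartan's lemma, the convergence is uniform on compact sets outside
discs, depending on $n$, whose radii have arbitrarily small sum. So, given
$\eps>0$ and $n$ large, the errors are smaller than $\eps$ along the whole of
$\Gamma_j(t)$ for all $t\in I_1\cup I_2\cup I_3$ outside a set of measure $\eps$.
(For $t\in I_3$ we do not consider $w_{j+1}$.) Call such values \emph{good}. We
fix $\eps$ small and construct three cycles.

Let $\gamma_j^2=\Gamma_j(t)$ for a good $t\in I_2$. By \eqref{eq:w}, we have
$|w_{j+1}-\delta_{j+1}x_j|<|\delta_{j+1}x_j|$ on this cycle, so
\begin{equation}\label{eq:g2}
\wind(w_{j+1},\gamma_j^2)=\wind(x_j,\gamma_j^2).
\end{equation}

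Next, take good values $t'<t''$ near the two ends of $I_3$, and let
$h=x_j^{d_j}/x_{j+1}$. The set $\{t'\leq\tau_j\leq t''\}$ is a finite union of
annuli. For good $t$, the function $g_n^{-1}\log|h|$ is close to
$\kappa(d_j-(d_j+1)t)$ on $\Gamma_j(t)$. Hence a generic intermediate level set
of $|h|$ is smooth, avoids the zeros of $x_jx_{j+1}$, and separates the two
boundary curves of each annulus. In each annulus choose a component of this level
set that is isotopic to the core, and orient it like $\Gamma_j(t')$. Let
$\gamma_j^3$ be the union of these curves. The form $dh/h$ is purely imaginary
and nonzero along $\gamma_j^3$, and so is $\omega_j\,dz$ along $\Gamma_j(t')$.
The two cycles have the same turning number, and $\omega_j$ has no zero in the
annuli. Therefore $h'/h$ and $\omega_j$ have the same winding number along
$\gamma_j^3$. By \eqref{eq:theta},
\begin{equation}\label{eq:g3}
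\wind(\theta_j,\gamma_j^3)=\wind(x_jx_{j+1}\omega_j,\gamma_j^3).
\end{equation}
The same construction with $I_1$ and $h=x_{j+1}^{d_{j+1}}/w_{j+1}$ gives a cycle
$\gamma_j^1$ such that
\begin{equation}\label{eq:g1}
\wind(\theta_{j+1},\gamma_j^1)=\wind(x_{j+1}w_{j+1}\omega_j,\gamma_j^1).
\end{equation}
We make these choices for $0\leq j<m$ and extend them by
$\gamma^k_{j+m}=\lambda^{-1}\gamma^k_j$.

The cycles $\gamma_j^2-\gamma_j^1$ and $\gamma_j^3-\gamma_j^2$ are the oriented
boundaries of compact regions in $O_j$, and the second region contains $K$. By
\eqref{eq:nest}, $\gamma_{j-1}^1-\gamma_j^3$ is the oriented boundary of a
compact region in $\CC^*$. The argument principle and
\eqref{eq:g2}--\eqref{eq:g1} give
\begin{align*}
\wind(\theta_{j+1},\gamma_j^1)
&\leq\wind(x_{j+1}w_{j+1}\omega_j,\gamma_j^2)
=\wind(x_jx_{j+1}\omega_j,\gamma_j^2)\\
&\leq\wind(x_jx_{j+1}\omega_j,\gamma_j^3)=\wind(\theta_j,\gamma_j^3)\\
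&\leq\wind(\theta_j,\gamma_{j-1}^1).
\end{align*}
The sequence $j\mapsto\wind(\theta_{j+1},\gamma_j^1)$ is thus monotone. It is
also periodic, because $\theta_{j+m}(z)=\lambda\theta_j(\lambda z)$. So all the
inequalities are equalities, and $x_jx_{j+1}\omega_j$ has no zero in $K$. Since
$K$ was arbitrary, both assertions follow.
\end{proof}

\begin{lemma}\label{lem:N}
There are $g_0>0$ and a locally constant function
$N\colon\{\sigma\in\cB:g(\sigma)\geq g_0\}\to\ZZ$ such that $N(\sigma)\to\infty$
as $g(\sigma)\to\infty$.
\end{lemma}

\begin{proof}
For a profile $u$ let $\Gamma(u)=\{\tau_0=1/2\}$, which is a smooth cycle by
Lemma \ref{lem:key}. Fix a metric on $L^1_\loc(\CC^*)^\ZZ$. For $\sigma\in\cB$
with $g(\sigma)>0$, choose a profile $u(\sigma)$ nearest to
$(g(\sigma)^{-1}\log^+|x_j|)_j$. Set
\[
N(\sigma)=\wind\big(x_1,\Gamma(u(\sigma))\big)
\]
whenever $x_1$ has no zero on this cycle.

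Suppose that $\sigma_n$ has profile $u$. Then $u(\sigma_n)\to u$. Let
$K=\{2/5\leq\tau_0\leq3/5\}$, where $\tau_0$ is the function attached to $u$. By
Lemma \ref{lem:tau}, for large $n$ the cycle $\Gamma(u(\sigma_n))$ lies in $K$
and is homologous to $\Gamma(u)$ in $K$. By Lemma \ref{lem:key}, $x_1$ has no
zero in $K$. Hence, for large $n$, the number $N(\sigma_n)$ is defined and
\begin{equation}\label{eq:N}
N(\sigma_n)=\wind(x_1,\Gamma(u)).
\end{equation}
Near $\Gamma(u)$ the functions $g_n^{-1}\log|x_1|$ are harmonic and converge to
$\kappa\tau_0$. Therefore
\[
\frac{N(\sigma_n)}{g_n}\longrightarrow
\frac{\kappa}{2\pi}\int_{\Gamma(u)}|\nabla\tau_0|\,|dz|>0 .
\]
Every sequence in $\cB$ with $g\to\infty$ has a subsequence with a profile. So
$N$ is defined for large $g$, and it tends to infinity with $g$.

Suppose that $N$ fails to be locally constant at points $\sigma_n$ with
$g_n\to\infty$. We may assume that $\sigma_n$ has a profile $u$. Choose
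$\sigma_n'\in\cB$ with $N(\sigma_n')\neq N(\sigma_n)$, so close to $\sigma_n$
that the sequence $\sigma_n'$ also has profile $u$ and the right-hand side of
\eqref{eq:N} is the same for $\sigma_n$ and $\sigma'_n$. Applying \eqref{eq:N} to
both sequences gives a contradiction.
\end{proof}

\section{Main Results}\label{sec:main}
The integer $N$ prevents a connected family of balanced cylinders from escaping
to infinity. Rigidity then follows from the maximum principle.

\begin{theorem}[Theorem \ref{thm:A}]\label{thm:rigid}
Let $f$ be a H\'enon map of degree $d$, and let $|\lambda|>1$ with
$\lambda\notin\cY_d$. Then every $\CC^*$-invariant holomorphic function on
$X_{\mathrm{red}}$ is locally constant.
\end{theorem}

\begin{proof}
The set $\{\sigma\in\cB:g(\sigma)=g_0\}$ is compact, so $N\leq N_0$ on it for
some $N_0$. For $k\geq N_0$, the set
\[
\cB_k=\{\sigma\in\cB:g(\sigma)\leq g_0\}\cup
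\{\sigma\in\cB:g(\sigma)\geq g_0,\ N(\sigma)\leq k\}
\]
is then open and closed in $\cB$. It is compact by Lemmas \ref{lem:bound} and
\ref{lem:N}. The sets $\cB_k$ exhaust $\cB$, so every closed connected subset of
$\cB$ is compact.

Let $Z$ be an irreducible component of $X_{\mathrm{red}}$. It is closed, and it
is invariant under the connected group $\CC^*$. Hence $\pi(Z)=Z\cap\cB$. This set
is closed, and it is connected by Lemma \ref{lem:retract}, so it is compact. An
invariant holomorphic function $h$ satisfies $h=h\circ\pi$. Thus $|h|$ attains
its maximum on $Z$, and $h$ is constant on $Z$.
\end{proof}

For the application we need not discuss convergence of the linearizing series,
since $X$ also represents infinitesimal families.

\begin{corollary}[Theorem \ref{thm:B}]\label{cor:lin}
Let $f$ be a H\'enon map of degree $d$ that is formally linearizable at a
resonant fixed point $\xi$ with multipliers $\lambda^a,\lambda^{-b}$. Then
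$\lambda$ is algebraic, and every conjugate $\lambda'$ of $\lambda$ satisfies
$|\lambda'|=1$, $\lambda'\in\cY_d$ or $1/\lambda'\in\cY_d$.
\end{corollary}

\begin{proof}
We first show that $|\lambda|>1$ implies $\lambda\in\cY_d$. Let
$\Phi\colon(\CC^2,0)\to(\CC^2,\xi)$ be a formal isomorphism with
$f(\Phi(s,t))=\Phi(\lambda^as,\lambda^{-b}t)$. For each $r$, the series
\[
\sigma(z)=\Phi(sz^a,tz^{-b})
\]
is a Laurent polynomial in $z$ modulo $(s,t)^r$, and it satisfies
$\sigma(\lambda z)=f(\sigma(z))$. It therefore defines a homomorphism
$\mathcal O_{X,\xi}\to\CC[s,t]/(s,t)^r$, where $\xi$ is regarded as a constant
cylinder. Choose linear forms $l_1,l_2$ on $\CC^2$ with
$l_1(\partial_s\Phi(0))=l_2(\partial_t\Phi(0))=1$. The function
\[
h=l_1(c_a)^b\,l_2(c_{-b})^a
\]
is holomorphic and invariant on $X$, and it vanishes at $\xi$. Its image under
the homomorphism is $s^bt^a$ plus terms of higher degree. If
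$\lambda\notin\cY_d$, Theorem \ref{thm:rigid} gives $h^k=0$ in
$\mathcal O_{X,\xi}$ for some $k$. This is impossible for $r>k(a+b)$.

If $|\lambda|<1$, we replace $\lambda$ by $1/\lambda$ and exchange $a$ and $b$.
We obtain $1/\lambda\in\cY_d$.

Finally, apply a field automorphism of $\CC$ to the coefficients of $f$ and
$\Phi$. The result is a H\'enon map of degree $d$ that is formally linearizable
at a resonant point. So the conclusion holds for every image $\lambda'$ of
$\lambda$ under such an automorphism. A transcendental number has images of
arbitrarily large modulus, whereas $\cY_d$ is bounded. Hence $\lambda$ is
algebraic, and its images are exactly its conjugates.
\end{proof}

\begin{remark}
The monomial map $(x,y)\mapsto(x^2y,xy)$ of $(\CC^*)^2$ is linearizable at
$(1,1)$, and its unstable multiplier there equals its dynamical degree. It thus
realizes equality in \eqref{eq:yoccoz}, with $p/q=0$. For H\'enon maps, the
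hypothesis $\lambda\notin\cY_d$ was used only to exclude profiles with
$\kappa=0$. We do not know whether such profiles exist.
\end{remark}

\end{document}
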